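\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator*{\Res}{Res}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theore}{Theorem}[section]
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Def}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Nonintegrability of the two-body problem on all non-flat analytic Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study two bodies on a real-analytic Riemannian manifold of dimension $n\geqslant2$, interacting through a potential with a power or logarithmic singularity at collision. If the metric is not flat, the complexified system is not meromorphically integrable, whatever the masses and the regular part of the potential. Thus integrability of the Newtonian two-body problem characterizes flat metrics. Complete sets of real polynomial integrals and of commuting differential operators are excluded as well. In dimension three we also find all pairs of a metric and an external field for which the problem is integrable for every value of the coupling constant.
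\end{abstract}

\section{Introduction}

The Kepler problem remains integrable on the sphere $\mathbf{S}^n$ and in the hyperbolic space $\mathbf{H}^n$. The two-body problem in these spaces does not reduce to it, because the motion of a center of mass cannot be split off.

Meromorphic nonintegrability was first proved for the restricted problem, by Ziglin \cite{Zi01} and by Maciejewski and Przybylska \cite{MP}. Shchepetilov \cite{Sh1} applied the Morales--Ramis theory \cite{MR} to the unrestricted problem on $\mathbf{S}^2$ and $\mathbf{H}^2$ with the Newton and oscillator potentials. He treated two further potentials in \cite{Sh2}. Chaotic motions on the sphere were observed numerically in \cite{BMK} and constructed by Bolotin \cite{Bol}. In the opposite direction, it follows from Arathoon's work \cite{Ar} that two equal masses on $\mathbf{S}^3$ form an integrable system when the potential is proportional to the cosine of their distance.

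All these results use the large isometry group. As pointed out in \cite{Sh1}, the usual nonintegrability methods break down when a system contains an arbitrary function, and that paper asks for a theorem covering a general class of potentials. Behind this lies a broader question: is there any curved geometry in which the Newtonian two-body problem is integrable?

We show that there is none among analytic metrics. Both the metric and the potential are functional parameters in our theorem. No symmetry is assumed, and only the leading singularity of the potential at collision is prescribed. The result applies, for example, to ellipsoids, to surfaces of revolution and to non-flat symmetric spaces of any rank.

The obstruction is local. Let two free bodies leave the same point with a complex relative velocity of zero length. In flat space the square of their distance vanishes identically. In a curved space it generally has a zero of order four, whose coefficient is a component of the curvature. For nearby motions this zero splits into four points. We show that the integrals of the potential along loops around these points generate a Poisson Lie algebra that is far from commutative.

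The use of such integrals along loops in complex time goes back to Kozlov \cite{Koz}; see also \cite{Zi82,Ya}. Perturbative criteria of this kind usually concern integrals that depend analytically or meromorphically on a small parameter. We avoid this assumption by using the convergence of iterated commutators of maps close to the identity. That idea is due to Zassenhaus for Lie groups and to Ghys \cite{Gh} for analytic diffeomorphisms; see also \cite{LR}.

\section{Two-body problems}\label{S2}

\subsection{Two bodies on a Riemannian manifold}

Let $M$ be a connected real-analytic Riemannian manifold of dimension $n\geqslant2$, not necessarily complete. Let $\rho$ be the distance between the positions $q_1,q_2$ of the bodies. The function $\sigma:=\rho^2$ is analytic near the diagonal. The Hamiltonian function is
\begin{equation}\label{H}
H=T+V(q_1,q_2),\qquad T=\frac{|p_1|^2}{2m_1}+\frac{|p_2|^2}{2m_2},\qquad m_1,m_2>0 .
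\end{equation}
For $\lambda\in\mathbb{R}$ put
$$
u_\lambda(\sigma):=\begin{cases}\sigma^\lambda\log\sigma,&\lambda=0,1,2,\ldots,\\ \sigma^\lambda&\text{otherwise.}\end{cases}
$$

\begin{Def}
The potential $V$ has a singularity of exponent $\lambda$ at a point $o\in M$ if near $(o,o)$ it is a finite sum
\begin{equation}\label{V}
V=W_0+W\,u_\lambda(\sigma)+\sum_{j\geqslant1}W_j\,\sigma^{\lambda_j}(\log\sigma)^{l_j},\qquad \lambda_j>\lambda,\quad l_j\in\mathbb{Z}_{\geqslant0},
\end{equation}
where $W,W_0,W_1,\ldots$ are analytic functions of $(q_1,q_2)$ and $W(q,q)$ is a nonzero constant $\kappa$.
\end{Def}

The potentials $1/\rho$, $\cot\rho$, $\coth\rho$ and $e^{-\rho}/\rho$ have the \emph{Newton exponent} $\lambda=-1/2$. Hadamard's fundamental solution of the Laplace equation on $M$ \cite{Had} has the form (\ref{V}) with $\lambda=1-n/2$. The term $W_0$ may contain arbitrary analytic external fields.

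To complexify the system, write $q_2=\exp_{q_1}r$ and take the components of $r$ in an analytic orthonormal frame. Then $\sigma=\langle r,r\rangle$. Throughout, $\langle\cdot,\cdot\rangle$ is the complex \emph{bilinear} scalar product, and a vector $v\neq0$ is \emph{null} if $\langle v,v\rangle=0$. Let $\Omega$ be the product of a complex ball around $q_1=o$ and a complex ball around $r=0$. We take it so small that the metric, its inverse and the coefficients in (\ref{V}) are holomorphic there. The function $H$ is holomorphic on $T^*\widehat\Omega$, where
$$
\widehat\Omega:=\{(q_1,r,\ell)\in\Omega\times\C:\ e^\ell=\sigma\}
$$
is the Riemann domain of $\log\sigma$. The map $(q_1,r,\ell)\mapsto e^{-\ell/2}r$ is a homotopy equivalence between $\widehat\Omega$ and the quadric $\langle r,r\rangle=1$, which retracts onto the real sphere. Hence $\widehat\Omega$ is connected, and the inclusion of its real part is a homotopy equivalence.

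\begin{Def}\label{DefInt}
A Hamiltonian system is integrable over $\Omega$ if, for some $d$, there are $d$ meromorphic vector fields and $4n-d$ meromorphic functions on $T^*\widehat\Omega$ with the following properties. The fields commute with each other and with the Hamiltonian field. The functions are first integrals of all these fields, including the Hamiltonian one. Both collections are independent at a generic point.
\end{Def}

This is integrability in the broad sense of Bogoyavlenskij \cite{Bog}. It includes Liouville integrability: take $2n$ integrals in involution and their Hamiltonian fields. The integrals may depend on $\rho$ and $\log\rho$, and their growth in the momenta is not restricted.

Our main result is the following theorem.

\begin{theore}\label{Main}
Suppose that $M$ is not flat and that $V$ has a singularity of some exponent $\lambda\in\mathbb{R}$ at $o$. Then, for all masses and every $\Omega$, system (\ref{H}) is not integrable over $\Omega$.

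Moreover, for all $E$ of sufficiently large modulus outside a countable set, the level $H=E$ in $T^*\widehat\Omega$ does not carry $2n-1$ generically independent meromorphic first integrals in involution.
\end{theore}

On a flat manifold every central potential $V(\rho)$ of the form (\ref{V}) is integrable over $\Omega$, by the classical integrals. So for each such potential \emph{the two-body problem is integrable if and only if the curvature of $M$ vanishes identically}. The example from \cite{Ar} shows that the singularity assumption cannot be dropped.

The next statement involves no complexification.

\begin{theore}\label{Real}
Under the assumptions of theorem \ref{Main}, consider any real neighborhood of $(o,o)$ with the diagonal removed. On this set:
\begin{enumerate}
\item system (\ref{H}) does not have $2n$ first integrals in involution that are polynomial in the momenta, have smooth coefficients and are independent almost everywhere;
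\item there are no $2n$ differential operators with smooth coefficients that commute with each other and with $-\frac1{2m_1}\Delta_1-\frac1{2m_2}\Delta_2+V$ and whose principal symbols are independent almost everywhere.
\end{enumerate}
\end{theore}

\subsection{Two bodies in an external field}

In flat space an external field produces tidal forces, as curvature does. Let $\Phi$ be a real-analytic function on $M$, and put
\begin{equation}\label{H0}
H_0=T+m_1\Phi(q_1)+m_2\Phi(q_2).
\end{equation}

\begin{theore}\label{Field}
Let $n=3$ and fix $\Omega$. The system $H_0+\eta/\rho$ is integrable over $\Omega$ for all real $\eta$ if and only if $M$ is flat and $\Hess\Phi$ is parallel, with eigenvalues
$$
(\varkappa,\varkappa,\varkappa),\qquad(\varkappa,\varkappa,4\varkappa)\qquad\text{or}\qquad(\varkappa,4\varkappa,4\varkappa),\qquad\varkappa\in\mathbb{R}.
$$
In all other cases it is nonintegrable over $\Omega$ for all small $\eta$ outside a countable set.
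\end{theore}

The three exceptions are the known integrable cases of two ions in a Paul trap and of two electrons in a quantum dot \cite{BKQW,SN}. For axially symmetric quadratic fields in flat space the integrable cases were determined in \cite{DMP}. The new assertion is that no other metric or field occurs.

\section{A criterion of nonintegrability}\label{S3}

For a finite-dimensional space $\E$ of holomorphic functions on a connected symplectic manifold, put $\E^{(0)}:=\E$ and
$$
\E^{(l+1)}:=\{\E^{(l)},\E^{(l)}\}+\{\E^{(l)},\{\E^{(l)},\E^{(l)}\}\},
$$
where the braces denote linear spans of Poisson brackets.

\begin{Def}
The space $\E$, or a set spanning it, is persistent if $\E^{(l)}\neq0$ for all $l$.
\end{Def}

This is a Lie algebra counterpart of the failure of pseudo-solvability in the sense of \cite{Gh}. Two elementary tests for persistence are proved in the appendix.

Consider $H_\eta=H_0+\eta V$, where $H_0$ is holomorphic on $T^*\Omega$ and $V$ is holomorphic on $\widehat\Omega$. Let $z(t)$ be a solution for $H_0$, defined in a disc of the complex $t$-plane. A loop $\Gamma$ in this disc is \emph{admissible} if $\sigma(z(t))$ does not vanish on $\Gamma$ and has winding number zero along it. An example is a figure eight around two simple zeros of $\sigma(z(t))$. Once a branch of $\log\sigma$ is chosen, the solution traces a closed path in $T^*\widehat\Omega$ as $t$ runs along $\Gamma$. The integral
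$$
\Pi_\Gamma:=\oint_\Gamma V(z(t))\,dt
$$
is called a \emph{period}. It is a holomorphic function on the symplectic manifold of nearby solutions. We say that \emph{the periods are persistent} if finitely many of them, defined near one solution, form a persistent set.

\begin{theore}\label{Crit}
If the periods are persistent, then $H_\eta$ is not integrable over $\Omega$ for all small $\eta\in\C$ outside a countable set.
\end{theore}

\begin{proof}
Let $\Pi_1,\ldots,\Pi_N$ span a persistent space $\E$. We may assume that all the loops start at $t=0$, and we identify solutions with their initial values in $T^*\widehat\Omega$. Continuing the solutions for $H_\eta$ along the $j$-th loop defines a map $G_j$ near $z(0)$. It is holomorphic in the point and in $\eta$. Variation of constants gives
$$
G_j=\id+\eta X_{\Pi_j}+O(\eta^2),
$$
where $X_f$ denotes the Hamiltonian field of $f$. Define finite sets of words by
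$$
\mathcal{S}_0=\{G_1,\ldots,G_N\},\qquad
\mathcal{S}_{l+1}=\{[A,B],\ [A,[B,C]]:\ A,B,C\in\mathcal{S}_l\}.
$$

\emph{The words tend to the identity.} We use a standard consequence of the Cauchy inequalities \cite{Gh,LR}, with an absolute constant $c_0$. Let $A,B$ be holomorphic and $\delta$-close to the identity on a ball of radius $R$, and let $c_0\delta\leqslant\tau<R$. Then $[A,B]$ is defined and $(c_0\delta^2/\tau)$-close to the identity on the ball of radius $R-\tau$.

Choose coordinates and $\eta_0>0$ so that for $|\eta|<\eta_0$ all $G_j$ are $\delta_0$-close to the identity on the ball of radius $2$, where $\delta_0=1/(16c_0)$. At the $l$-th step apply the estimate twice with $\tau=2^{-l-2}$. By induction, the elements of $\mathcal{S}_l$ are defined on the ball of radius $1+2^{-l}$, are $4^{-l}\delta_0$-close to the identity there, and are holomorphic in $\eta$ for $|\eta|<\eta_0$.

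\emph{The words do not become trivial.} If $A=\id+\eta^aX_f+O(\eta^{a+1})$ and $B=\id+\eta^bX_g+O(\eta^{b+1})$, then
$$
[A,B]=\id\pm\eta^{a+b}X_{\{f,g\}}+O(\eta^{a+b+1}).
$$
Since $\E^{(l+1)}\neq0$, one of the iterated brackets spanning $\E^{(l)}$ is nonconstant. The corresponding word in $\mathcal{S}_l$ is therefore the identity map for at most countably many $\eta$. Fix $\eta$ outside the union of these countable sets over all $l$.

\emph{Conclusion.} Suppose that $H_\eta$ is integrable. Near a generic point of the unit ball there are coordinates $(I,\varphi)$ in which the integrals of definition \ref{DefInt} are the $I_j$ and the fields are the $\partial/\partial\varphi_j$. Each $G_j$ is a composition of local flow maps of $H_\eta$, so all words preserve these integrals and fields. For large $l$ the elements of $\mathcal{S}_l$ map a fixed small polydisc into the chart. On it they must have the form $(I,\varphi)\mapsto(I,\varphi+a(I))$. Such maps commute. By the identity theorem all elements of $\mathcal{S}_{l+1}$ are trivial, contrary to the choice of $\eta$.
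\end{proof}

\section{Particular solutions and variational equations}\label{S4}

The operations listed in lemma \ref{LemRed} are called \emph{reductions}. If a reduction of a set of functions is persistent, then so is the set itself. In this section we reduce the periods to explicit functions.

\subsection{Two bodies near a common trajectory}

Let $H_0$ be given by (\ref{H0}); the case needed for theorem \ref{Main} is $\Phi=0$. Both bodies obey the equation $\nabla_t\dot q=-\grad\Phi$. Let $\gamma$ be a real or complex solution of it, defined in a disc around $t=0$, with $(\gamma(t),\gamma(t))\in\Omega$. In a parallel orthonormal frame the variational equations along $\gamma$ are
\begin{equation}\label{VE}
\ddot Y=-K(t)Y,\qquad K=R(\cdot,\dot\gamma)\dot\gamma+\Hess\Phi .
\end{equation}
Here $R$ is the curvature tensor, and the matrix $K$ is symmetric. The solutions form a vector space $\mathcal{J}$ with the symplectic form $\omega=\sum d\dot Y_j\wedge dY_j$. By the \emph{periods of} (\ref{VE}) we mean the functions
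\begin{equation}\label{HillPer}
Y\mapsto\oint_\Gamma u_\lambda\bigl(\langle Y(t),Y(t)\rangle\bigr)\,dt,
\end{equation}
where $\Gamma$ is admissible for $\langle Y,Y\rangle$.

\begin{Lem}\label{LemHill}
If the periods of (\ref{VE}) are persistent, then so are the periods of potential (\ref{V}).
\end{Lem}

\begin{proof}
On the manifold of one-body solutions choose a Darboux chart with values in $\mathcal{J}$, centered at $\gamma$ and tangent to the identity there. If the two bodies have coordinates $Z_1,Z_2$, put
$$
Z=\frac{m_1Z_1+m_2Z_2}{m_1+m_2},\qquad Y=Z_2-Z_1 .
$$
The symplectic form becomes $(m_1+m_2)\,\omega_Z+\frac{m_1m_2}{m_1+m_2}\,\omega_Y$. Replace $(Z,Y)$ by $(\eps Z,\eps Y)$. This multiplies the form by $\eps^2$, and
$$
\sigma=\eps^2\langle Y(t),Y(t)\rangle+O(\eps^3).
$$
Terms holomorphic in the disc do not contribute to a period. This removes $W_0$ and, when $\lambda=0,1,\ldots$, the term $W\sigma^\lambda\log\eps^2$. The last sum in (\ref{V}) contributes $o(\eps^{2\lambda})$. Hence $\kappa^{-1}\eps^{-2\lambda}\Pi_\Gamma$ tends to (\ref{HillPer}) as $\eps\to+0$, and lemma \ref{LemRed} applies.
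\end{proof}

\subsection{A collision with null relative velocity}

For a null vector $v$ put
$$
k(t,v):=\langle K(t)v,v\rangle .
$$
Put also $\nu:=2\lambda+1$ and
\begin{equation}\label{Cj}
\mu_j:=\frac{2\nu-1-2j}{3},\qquad
C_j:=\frac{\boldsymbol\Gamma\bigl((\lambda+j+1)/3\bigr)}{j!\;\boldsymbol\Gamma(\mu_j+1)},\qquad j=0,1,2,\ldots,
\end{equation}
where $\boldsymbol\Gamma$ is Euler's gamma function. Every pole of the numerator is a pole of the denominator, so $C_j$ extends to an entire function of $\lambda$. It can vanish only if $\mu_j$ is a negative integer.

\begin{Lem}\label{LemModel}
Suppose that $k(0,v_0)\neq0$ for some null vector $v_0$. Then the set of monomials
$$
x^{\mu_j}y^\nu,\qquad j\in\{0,1,2\},\quad C_j\neq0,
$$
in canonical variables $x,y$ is a reduction of a set of three periods of (\ref{VE}).
\end{Lem}

\begin{proof}
Rotating the frame and rescaling $v_0$, we may assume that $v_0=e_1+ie_2$. Put $\xi=Y_1-iY_2$, $\zeta=Y_1+iY_2$ and $w=(Y_3,\ldots,Y_n)$. Then $\langle Y,Y\rangle=\xi\zeta+\langle w,w\rangle$, and the coefficient of $\xi$ in the equation for $\ddot\zeta$ is $-k(t,v_0)/2$. With $b=-k(0,v_0)/12$, substitute
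\begin{equation}\label{Scale}
t\to\eps t,\qquad\xi\to\eps\xi,\qquad w\to\sqrt b\,\eps^2w,\qquad\zeta\to b\,\eps^3\zeta .
\end{equation}
This multiplies $\langle Y,Y\rangle$ by $b\eps^4$ and $\omega$ by $b\eps^3$. The new equations are holomorphic in $\eps$, and at $\eps=0$ they read
\begin{equation}\label{Model}
\ddot\xi=0,\qquad\ddot w=0,\qquad\ddot\zeta=6\xi .
\end{equation}
So the periods of (\ref{Model}), as functions of the initial data, are limits of multiples of periods of (\ref{VE}). They are invariant under $w\mapsto-w$, and we restrict them to the solutions with $w\equiv0$. For $\dot\xi\neq0$ these solutions are
\begin{equation}\label{Sol}
\xi=c\tau,\qquad\zeta=c(\tau^3+\alpha\tau+\beta),\qquad\tau=t-t_0 .
\end{equation}
The Hamiltonian function of this system for the form $d\dot\xi\wedge d\zeta+d\dot\zeta\wedge d\xi$ is $h=\dot\xi\dot\zeta-3\xi^2=c^2\alpha$. In the parameters of (\ref{Sol}) this form equals
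$$
c\,dc\wedge d\beta-dh\wedge dt_0=dx\wedge dy-dh\wedge dt_0,\qquad x:=c^3\beta,\quad y:=1/c .
$$
With $\tau=y\theta$ we have $\xi\zeta=y^2\theta(\theta^3+h\theta+x)$. Up to constant factors, the periods are therefore
$$
y^\nu\oint u_\lambda\bigl(\theta(\theta^3+h\theta+x)\bigr)\,d\theta .
$$
They do not depend on $t_0$. Hence their brackets are computed in the variables $x,y$, with $h$ as a parameter.

Let $x\neq0$, let $h$ be small, and let $a$ be one of the three cube roots of $-x$. Take the figure eight along the segment from $0$ to $a$, and put $\theta=as$. Up to a constant factor the period is
\begin{equation}\label{Eight}
y^\nu a^{4\lambda+1}\oint u_\lambda\bigl(s(1-s^3-ha^{-2}s)\bigr)\,ds ,
\end{equation}
where the contour is a fixed figure eight around $0$ and $1$. With a suitable orientation and branch,
$$
\binom{\lambda}{j}\oint s^{\lambda+j}(1-s^3)^{\lambda-j}\,ds=\tfrac13\bigl(1-e^{2\pi i\lambda}\bigr)\boldsymbol\Gamma(\lambda+1)\,C_j .
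$$
For large $\operatorname{Re}\lambda$ this is Euler's beta integral, and both sides are entire in $\lambda$. The factor in front of $C_j$ vanishes only at $\lambda=0,1,\ldots$, where it has simple zeros. At these points we differentiate the identity in $\lambda$, which produces the logarithm in $u_\lambda$. Thus for every $\lambda$ the period (\ref{Eight}) is a nonzero constant multiple of
$$
y^\nu\sum_{j\geqslant0}C_j(-h)^ja^{4\lambda+1-2j}.
$$
Linear combinations over the three values of $a$ separate the residue classes of $j$ modulo $3$. Divide the combination belonging to $j\in\{0,1,2\}$ by $h^j$ and let $h\to0$. The limit is a nonzero multiple of $C_jx^{\mu_j}y^\nu$.
\end{proof}

\subsection{The Newton exponent}

For $\lambda=-1/2$ we have $\nu=0$, and the monomials of lemma \ref{LemModel} commute. One more period is needed.

For null $v$, let $L_{r,v}$ be the solution of (\ref{VE}) that vanishes at time $t=r$ and has velocity $v$ there. With $\tau=t-r$,
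$$
L_{r,v}=\tau v-\tfrac16\tau^3K(r)v-\tfrac1{12}\tau^4\dot K(r)v+O(\tau^5).
$$
Writing $\dot k=\partial k/\partial t$, we get
\begin{equation}\label{Four}
\langle L_{r,v},L_{r,v}\rangle=-\tfrac13k(r,v)\,\tau^4-\tfrac16\dot k(r,v)\,\tau^5+O(\tau^6).
\end{equation}
Let $k(0,v_0)\neq0$. For $Y$ near $L_{0,v_0}$, the function $\langle Y,Y\rangle$ has four zeros inside a fixed small circle around $t=0$. Integrating over this circle, put
$$
\Theta(Y):=\frac1{2\pi i}\oint\frac{dt}{\sqrt{\langle Y,Y\rangle}} .
$$
This function is holomorphic near $L_{0,v_0}$. The rule $\Theta(cY)=c^{-1}\Theta(Y)$ extends it to a conic neighborhood.

Wherever one of the four zeros is simple, $2\pi i\,\Theta$ is a period. Indeed, append to the circle a loop running four times clockwise around that zero. The result is admissible. The added loop contributes nothing, because it is contractible on the Riemann surface of the square root, where the integrand is holomorphic at the branch point.

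By (\ref{Four}),
\begin{equation}\label{ThetaL}
\Theta(L_{r,v})=-\frac{\dot k}{4k}\Bigl(-\frac k3\Bigr)^{-1/2},\qquad k=k(r,v).
\end{equation}

\section{Proof of nonintegrability}\label{S5}

Good pairs of monomials are defined in the appendix. They are persistent by lemma \ref{LemMon}.

\begin{Lem}\label{LemA}
Let $\lambda\neq-1/2$, and let $k(0,v_0)\neq0$ for some null $v_0$. Then the periods of (\ref{VE}) are persistent.
\end{Lem}

\begin{proof}
For the pair $x^{\mu_j}y^\nu$, $x^{\mu_l}y^\nu$, the numbers (\ref{Triple}) multiplied by $3$ are
$$
2\nu(l-j),\qquad\nu(2l-2j+1)+2j+1,\qquad\nu(2l-2j-1)-2l-1 .
$$
Here $\nu\neq0$. So the pairs $(j,l)=(0,1)$, $(0,2)$, $(1,2)$ are good unless, respectively,
$$
\nu\in\{-1/3,\,3\},\qquad\nu\in\{-1/5,\,5/3\},\qquad\nu\in\{-1,\,5\}.
$$
At most one of $\mu_0,\mu_1,\mu_2$ is an integer, so at most one of $C_0,C_1,C_2$ vanishes. Hence lemma \ref{LemModel} provides a good pair whenever $\nu$ is not one of these six values.

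At the six values, a negative integer occurs among $\mu_0,\mu_1,\mu_2$ only for $\nu=-1$, $j=0$. In that case $\lambda=-1$, and (\ref{Cj}) gives $C_0=4$. So all three monomials are available at each of the six values, and two of the three pairs are good.
\end{proof}

\begin{Lem}\label{LemB}
Let $\lambda=-1/2$, and let $v_0$ be a null vector with $k(0,v_0)\neq0$ and $\dot k(0,v_0)=0$. Suppose that $\dot k(t,v)$ does not vanish identically for $t$ near $0$ and null $v$ near $v_0$. Then the periods of (\ref{VE}) are persistent.
\end{Lem}

\begin{proof}
\emph{Step 1: a critical point of $\Theta$ on a line.} Choose a holomorphic curve $v(r)$ of null vectors with $v(0)=v_0$, $v'(0)=0$ and $\dot k(r,v(r))\not\equiv0$. This is possible because the graphs of curves satisfying the first two conditions cover an open set arbitrarily near $(0,v_0)$. Put
$$
L_r=L_{r,v(r)},\qquad P_r=\partial L_r/\partial r\in\mathcal{J},\qquad\phi(r)=\Theta(L_r).
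$$
By (\ref{ThetaL}), $\phi$ has a zero of finite positive order at $r=0$. The function
$$
g(r,\delta):=\Theta(P_r+\delta^{-1}L_r)=\delta\,\Theta(L_r+\delta P_r)=\delta\phi(r)+\delta^2\phi'(r)+O(\delta^3)
$$
is holomorphic near the origin. Write $\partial g/\partial\delta=r^N\psi(r,\delta)$ with $\psi(0,\cdot)\not\equiv0$. The number $N$ is at most the order of $\phi'$, which is less than the order of $\phi$. Hence $\psi(0,0)=0$.

By Rouch\'e's theorem, for small $r\neq0$ the function $\psi(r,\cdot)$ has a zero $\delta$ tending to $0$ with $r$. We have $\delta\neq0$ because $\phi(r)\neq0$. Fix such small $r$ and $\delta$. The restriction of $\Theta$ to the line $P_r+\C L_r$ is then nonconstant and has a critical point at $Y_*=P_r+\delta^{-1}L_r$.

\emph{Step 2: a logarithmic period.} Differentiating the initial conditions of $L_r$ gives $P_r(r)=-v(r)$ and $\dot P_r(r)=v'(r)$. Therefore, with $\tau=t-r$,
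$$
\langle P_r,P_r\rangle=(\langle v',v'\rangle-k)\tau^2+O(\tau^3),\qquad
2\langle L_r,P_r\rangle=\tfrac43k\tau^3+O(\tau^4).
$$
The second formula is the derivative of (\ref{Four}) with respect to $r$. Putting $\tau=\delta\theta$, we obtain
$$
\langle Y_*,Y_*\rangle=-\tfrac13k\,\delta^2\theta^2\bigl(\theta^2-4\theta+3+o(1)\bigr)
$$
as $r,\delta\to0$, uniformly for bounded $\theta$. So $\langle Y_*,Y_*\rangle$ has a zero of order exactly two at $t=r$, and two simple zeros.

For $Y$ near $Y_*$, let $x(Y)$ be the value of $\langle Y,Y\rangle$ at its critical point near $t=r$. Along our line $x=0$ and $dx=-2\langle v(r),dY(r)\rangle\neq0$. The Hamiltonian field of $x$ there leaves $Y(r)$ fixed and shifts $\dot Y(r)$ along $v(r)$, so it is a multiple of $L_r$. Thus the line is a trajectory of this field.

For $x\neq0$ the double zero splits into two. Let $f$ be the period of a figure eight around one of them and one of the other two zeros. One turn of $x$ around $0$ interchanges the two close zeros. This changes $f$, up to sign, by the integral of $\langle Y,Y\rangle^{-1/2}dt$ over a small circle around both of them. The latter integral is holomorphic at $Y_*$. It is nonzero there, since the integrand has a simple pole at $t=r$. Also $f$ grows at most logarithmically as $x\to0$ in a sector. By the removable singularity theorem,
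$$
f=A\log x+B,\qquad A(Y_*)\neq0,
$$
with $A,B$ holomorphic near $Y_*$.

\emph{Step 3: reduction.} Complete $x$ to Darboux coordinates $(x,y,z)$ centered at $Y_*$, with $y$ conjugate to $x$ and $z\in\C^{2n-2}$. The $y$-axis is our line. On it $\Theta-\Theta(Y_*)$ has a zero of some finite order $j\geqslant2$. The substitution
$$
(x,y,z)\to(\eps^{2j+1}x,\ \eps y,\ \eps^{j+1}z)
$$
multiplies the symplectic form by a constant. After subtracting constants and rescaling, $f$ and $\Theta$ tend to $\log x$ and $y^j$; here we use $\eps\log\eps\to0$.

The bracket of the limits is $jx^{-1}y^{j-1}$. Its brackets with $y^j$ and $\log x$ are nonzero multiples of $x^{-2}y^{2j-2}$ and $x^{-2}y^{j-2}$. For this pair the numbers (\ref{Triple}) are $2j$, $4j$, $j$, so it is good. It lies in $\E^{(1)}$, where $\E$ is the span of $\log x$ and $y^j$. Hence $\E$ is persistent.
\end{proof}

\begin{Lem}\label{LemC}
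Let $\lambda=-1/2$, and let $K$ be a constant real symmetric matrix with two eigenvalues $K_1,K_2$ such that
$$
(K_1-K_2)(4K_1-K_2)(K_1-4K_2)\neq0 .
$$
Then the periods of (\ref{VE}) are persistent.
\end{Lem}

\begin{proof}
Let $e_1,e_2$ be corresponding unit eigenvectors. The reflection in their plane preserves (\ref{VE}), so by lemma \ref{LemRed} we may assume $n=2$. Put $v_0=e_1+ie_2$. Then $k=K_1-K_2\neq0$, and $\Theta(L_{0,v_0})=0$ by (\ref{ThetaL}).

We claim that $\Theta\not\equiv0$. We have $L_{0,v_0}=(s_1,is_2)$, where $s_j=\sin(\sqrt{K_j}\,t)/\sqrt{K_j}$, with $s_j=t$ if $K_j=0$. The expansions are
\begin{align*}
s_1^2-s_2^2&=\frac{K_2-K_1}{3}\,t^4\Bigl(1-\frac{2(K_1+K_2)}{15}t^2+\frac{K_1^2+K_1K_2+K_2^2}{105}t^4+\ldots\Bigr),\\
s_1\dot s_1&=t\Bigl(1-\frac{2K_1}{3}t^2+\frac{2K_1^2}{15}t^4+\ldots\Bigr).
\end{align*}
Hence the derivative of $\Theta$ at $L_{0,v_0}$ in the direction $(\dot s_1,0)\in\mathcal{J}$ is
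$$
-\Res_{t=0}\frac{s_1\dot s_1}{(s_1^2-s_2^2)^{3/2}}
=-\Bigl(\frac{K_2-K_1}{3}\Bigr)^{-3/2}\frac{(4K_1-K_2)(K_1-4K_2)}{210}\neq0 .
$$

Now carry $\Theta$ through the reductions in the proof of lemma \ref{LemModel}. By homogeneity, $\dot\xi\,\Theta$ is a power series in $\xi/\dot\xi$, $\dot\zeta/\dot\xi$, $\zeta/\dot\xi$, where all values are taken at $t=0$. This series is nonzero and has no constant term. Substitution (\ref{Scale}) gives its three variables the weights $1,2,3$. So $\Theta=\eps^N(Q+O(\eps))$ with $N\geqslant1$ and $Q\neq0$.

In the parameters (\ref{Sol}), $cQ$ is a polynomial of weight $N$ in $t_0,\alpha,\beta$, which have the weights $1,2,3$. Since $K$ is constant, $\Theta$ is invariant under small time shifts. Therefore $Q$ does not depend on $t_0$. As $\alpha=hy^2$ and $\beta=xy^3$,
$$
Q=y^{N+1}\sum_{2l+3j=N}a_{lj}h^lx^j .
$$
Dividing by the lowest power of $h$ and letting $h\to0$, we get a multiple of a monomial $x^jy^{N+1}$ with $0\leqslant j\leqslant N/3$. In the same limit lemma \ref{LemModel} gives $x^{\mu_0}=x^{-1/3}$. For the pair $x^{-1/3}$, $x^jy^{N+1}$ the numbers (\ref{Triple}) are
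$$
-\frac{N+1}3,\qquad-\frac N3,\qquad j-\frac{4(N+1)}3 .
$$
All three are negative, so the pair is good.
\end{proof}

\begin{proof}[Proof of theorem \ref{Main}]
Take $H_0=T$. Since $M$ is analytic, connected and not flat, there are points arbitrarily near $o$ with a tangent $2$-plane of nonzero sectional curvature. On such a plane, the linear form
$$
e\mapsto\langle(\nabla_eR)(e_2,e_1)e_1,e_2\rangle
$$
does not depend on the orthonormal basis $e_1,e_2$. Choose the basis so that $e_1$ lies in its kernel. Let $\gamma$ be the geodesic with $\dot\gamma(0)=e_1$, and let $v_0=e_1+ie_2$. Then
$$
K(t)e_1\equiv0,\qquad k(0,v_0)\neq0,\qquad\dot k(0,v_0)=0 .
$$

If $\lambda\neq-1/2$, lemma \ref{LemA} applies. If $\lambda=-1/2$, lemma \ref{LemB} applies unless $\dot k$ vanishes identically near $(0,v_0)$. In that case $\dot K\equiv0$. For $n=2$ this follows directly from $\dot Ke_1=0$. For $n\geqslant3$ the null cone is irreducible, so $\dot K$ is a scalar matrix, and it annihilates $e_1$. Thus $K$ is constant and has both a zero and a nonzero eigenvalue, so lemma \ref{LemC} applies.

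By lemma \ref{LemHill}, the periods of $V$ are persistent in all cases. By theorem \ref{Crit}, the system $T+\eta V$ is not integrable over $\Omega$ for some $\eta\neq0$. The substitution $p\to p/\sqrt\eta$ transforms $H$ into $\eta^{-1}(T+\eta V)$ and multiplies the symplectic form by a constant. Hence $H$ is not integrable over $\Omega$.

For the last assertion, choose the base point in the domain of the periods so that $T=E_0\neq0$ there. The periods are first integrals of $T$. They and their iterated brackets are homogeneous in the momenta, so a nonzero iterated bracket cannot vanish identically on the level $T=E_0$. Therefore the periods descend to a persistent set on the local space of trajectories of this level, which is symplectic of dimension $4n-2$.

By means of a transversal section, identify this space with the local space of trajectories of the level $T+\eta V=E_0$, holomorphically in $\eta$. The maps $G_j$ descend to it and again have the form $\id+\eta X_{\Pi_j}+O(\eta^2)$. They are symplectic for the reduced form of the perturbed level. So they preserve any $2n-1$ integrals in involution on that level, together with their Hamiltonian fields. The proof of theorem \ref{Crit} now excludes such integrals for small $\eta$ outside a countable set. Finally, the level $T+\eta V=E_0$ corresponds to $H=E_0/\eta$.
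\end{proof}

The proof also covers any larger number of bodies. It suffices that, for the other bodies near some fixed positions, the total potential has the form (\ref{V}) with coefficients analytic in all positions. In lemma \ref{LemHill} the Darboux coordinates of the other bodies are multiplied by $\eps$ too, and they disappear in the limit.

\begin{proof}[Proof of theorem \ref{Real}]
Choose $\Omega$ with its real part in the given neighborhood. Let $Q=Q_N+\ldots+Q_0$ be a polynomial integral, or the full symbol in local coordinates of a commuting operator. Here $Q_j$ is homogeneous of degree $j$ in the momenta. The commutation relation gives equations $\{T,Q_j\}=B_j$, where $B_j$ is a linear differential expression in $Q_{j+1},\ldots,Q_N$. Its coefficients are holomorphic on $\widehat\Omega$, and they involve $V$ only for $j\leqslant N-2$.

The Killing operator $Q_j\mapsto\{T,Q_j\}$ is of finite type (see, e.g., \cite{Wo}). That is, all derivatives of order $j+1$ of the coefficients of $Q_j$ are linear combinations of their lower derivatives and of derivatives of the coefficients of $B_j$. The factors are polynomial in the metric, its inverse and its derivatives. By descending induction, the $j$-jet of $Q_j$ satisfies a linear inhomogeneous system of total differential equations with holomorphic coefficients. So $Q_j$ is analytic and continues along every path in $\widehat\Omega$. The continuation is single-valued, because the real part of $\widehat\Omega$ carries its fundamental group. The first assertion now follows from theorem \ref{Main}.

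In the quantum case the same argument shows that $Q_N$ and $Q_{N-1}$ are holomorphic on $T^*\Omega$. The equation for $Q_{N-2}$ then says that $\{T,Q_{N-2}\}+\{V,Q_N\}$ is holomorphic on $T^*\Omega$. Integrate this function along an admissible loop of a free motion. Since $\{T,Q_N\}=0$, we get $\{\Pi_\Gamma,Q_N\}=0$.

The principal symbols of the $2n$ operators would thus be independent functions in involution that commute with all periods. The Hamiltonian fields of the periods would be tangent to their Lagrangian level sets, and the periods would commute with each other. This contradicts the persistence established in the proof of theorem \ref{Main}.
\end{proof}

\begin{proof}[Proof of theorem \ref{Field}]
In the three listed cases the center of mass separates and obeys a linear equation. The relative motion is Liouville integrable, with integrals polynomial in the momenta, the coordinates and $1/\rho$ \cite{BKQW,SN}. If $M$ is not flat, theorem \ref{Main} applies for every $\eta\neq0$, with the external field included in $W_0$.

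So let $M$ be flat, and use Cartesian coordinates near $o$. By lemma \ref{LemHill} and theorem \ref{Crit}, we may assume that the periods of (\ref{VE}) are not persistent for any $\gamma$. We show that $K=\Hess\Phi$ is constant. Lemma \ref{LemC} then implies that any two distinct eigenvalues have ratio $4$ or $1/4$, which leaves exactly the listed cases.

Let $\Psi$ be the symmetric tensor of third derivatives of $\Phi$. We use the following observation. If $\Psi(e,\cdot,\cdot)=a(e)\langle\cdot,\cdot\rangle$ for all $e$ in a subspace of dimension at least two, then $a=0$ on this subspace. Indeed, symmetry gives $a(e)e'=a(e')e$.

Suppose that $\Psi\not\equiv0$. By the observation, there is a real open set on which $\Psi\neq0$ and $K$ is not scalar. At a point of this set take a null $v_0$ with $\langle Kv_0,v_0\rangle\neq0$. The complex vectors $e$ with $\Psi(e,v_0,v_0)=0$ form a subspace of codimension at most one. For the trajectory with initial velocity $e$ in this subspace, lemma \ref{LemB} and the irreducibility of the null cone show that
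\begin{equation}\label{Scalar}
\Psi(\dot\gamma(t),\cdot,\cdot)\ \text{ is a scalar matrix for all small }t .
\end{equation}
At $t=0$ the observation gives $\Psi(e,\cdot,\cdot)=0$ on this subspace. Hence locally $\Psi=f\,u\otimes u\otimes u$, where $u$ is a real analytic unit vector field and $f\neq0$. Now take $e=0$ in (\ref{Scalar}). A scalar matrix of rank at most one is zero, so $\langle u,\dot\gamma\rangle\equiv0$. Therefore $\langle u,\grad\Phi\rangle=0$.

The symmetry of the fourth derivatives of $\Phi$ gives $\partial_eu=0$ for $e\perp u$. Put $u':=\partial_uu$. Differentiating $\langle u,\grad\Phi\rangle=0$, we get
$$
Ku=\chi u,\qquad\chi=-\langle u',\grad\Phi\rangle .
$$
Differentiating $Ku=\chi u$ along $u$ gives $\partial_u\chi=f$ and $Ku'=\chi u'$. Since $f\neq0$, we have $\chi\not\equiv0$, and so $u'\neq0$ on an open set. There $e=u'/|u'|$ is a unit eigenvector field with eigenvalue $\chi$, orthogonal to $u$. Hence $\partial_u\chi=\Psi(u,e,e)=0$, which contradicts $\partial_u\chi=f$.
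\end{proof}

\section{Conclusion}

For every interaction of the form (\ref{V}), any nonzero curvature destroys the complete integrability of the two-body problem. In constant curvature this gives a general class of nonintegrable potentials of the kind asked for in \cite{Sh1}. Our theorems concern the unreduced system and singularities at collision. They do not contain the results of \cite{Sh1} on individual momentum levels or on the oscillator potential.

Two questions are not settled here. We exclude complete sets of integrals, but on a manifold with few isometries a single additional integral is not ruled out. Also, the argument takes place in the complex domain, so it says nothing about real-analytic integrals that do not extend to all complex momenta.

\appendix
\section{Appendix}

\begin{Lem}\label{LemRed}
Let a finite set of holomorphic functions be obtained from another one by a sequence of the following operations:
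\begin{enumerate}
\item taking linear combinations, adding constants, continuing analytically, or making a change of variables that multiplies the symplectic form by a nonzero constant;
\item restricting to the fixed manifold of a symplectic involution that preserves the functions, or fixing the value of a Darboux coordinate whose conjugate does not occur in them;
\item passing to a locally uniform limit as $\eps\to+0$ of sets $f_1^\eps,\ldots,f_N^\eps$ obtained by the preceding operations, defined on a fixed connected domain and real-analytic in $\eps>0$.
\end{enumerate}
If the new set is persistent, then so is the original one.
\end{Lem}

\begin{proof}
The operations of the first two kinds either pass to a subspace or respect Poisson brackets up to a constant factor. For the involution, note that the Hamiltonian field of an invariant function is tangent to the fixed manifold, which is symplectic.

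Consider the third operation, and let $\E$ be the span of the limits. For each $l$, one of the iterated brackets spanning $\E^{(l)}$ is nonzero at some point. The value at this point of the same bracket of the $f_j^\eps$ is analytic in $\eps$ and has a nonzero limit. So it vanishes for at most countably many $\eps$. For $\eps$ outside the union of these sets, the set $f_1^\eps,\ldots,f_N^\eps$ is persistent.
\end{proof}

Let $\{x,y\}=1$, and consider monomials $e_A=x^{A_1}y^{A_2}$, $A\in\mathbb{R}^2$, on a simply connected domain where $xy\neq0$. With $\mathbf{1}=(1,1)$,
$$
\{e_A,e_B\}=\det(A,B)\,e_{A+B-\mathbf{1}} .
$$
The pair $e_A,e_B$ is called \emph{good} if the three numbers
\begin{equation}\label{Triple}
D=\det(A,B),\qquad D_1=D-A_1+A_2,\qquad D_2=D+B_1-B_2
\end{equation}
are nonzero.

\begin{Lem}\label{LemMon}
A good pair is persistent.
\end{Lem}

\begin{proof}
Let $\E$ be its span. By induction it suffices to find a good pair in $\E^{(1)}$. Put $C=A+B-\mathbf{1}$, $A'=A+C-\mathbf{1}$ and $B'=B+C-\mathbf{1}$. Since $\det(A,C)=D_1$ and $\det(C,B)=D_2$, the space $\E^{(1)}$ contains $e_C$, $e_{A'}$ and $e_{B'}$. The triples (\ref{Triple}) for the three pairs are
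\begin{align*}
(e_C,e_{B'}):&\quad(D_1,\ 2D_1-D_2,\ 2D_2-D),\\
(e_{A'},e_C):&\quad(D_2,\ 2D_1-D,\ 2D_2-D_1),\\
(e_{A'},e_{B'}):&\quad(2D_1+2D_2-D,\ 4D_1+D_2-2D,\ D_1+4D_2-2D).
\end{align*}
The first two pairs both fail to be good only if $(D,D_1,D_2)$ is proportional to $(2,1,1)$, $(2,1,2)$ or $(2,2,1)$. The third triple is then proportional to $(2,1,1)$, $(4,2,5)$ or $(4,5,2)$, respectively, so the third pair is good.
\end{proof}

\end{document}
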